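# The TAP free energy is a tight evidence lower bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** Variational inference with the Thouless–Anderson–Palmer (TAP) functional is a nonconvex optimization problem. Its global optimum is conjectured to give the log-evidence and the posterior mean. We prove this for spiked matrices, spiked tensors and linear regression with Gaussian design.

For an arbitrary bounded prior and any signal strength, the TAP optimum lies between $\log Z-o(n)$ and $\log Z+O(\log n)$ with high probability, where $Z$ is the evidence. For i.i.d. priors, away from first-order phase transitions, every near-optimizer recovers the posterior mean. This settles conjectures of Celentano–Fan–Mei and Celentano–Fan–Lin–Mei. We also prove the conjecture that, in $\mathbb Z_2$-synchronization, approximate message passing converges at fixed dimension for every signal strength $\lambda>1$.

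## 1. Introduction

The mean-field evidence lower bound never exceeds the log-evidence, but in high dimensions it is not tight and its optimizer is inconsistent. The proposed remedy is to add the TAP correction [TAP, KMTZ]. The corrected functional is no longer a deterministic lower bound, and it need not be concave. Its global maximizer could therefore be spurious.

The best previous results are the following.

- **$\mathbb Z_2$-synchronization.** Fan, Mei and Montanari [FMM] proved that the global optimizer is Bayes-optimal for sufficiently large $\lambda$. Celentano, Fan and Mei [CFM] constructed a Bayes-optimal *local* optimizer for every $\lambda>1$ and conjectured that it is global [CFM, §4.2].
- **Regression with the uniform prior on a sphere.** Qiu and Sen [QS] proved the TAP formula at high noise. Yu and Liu [YL, LY] proved it at every noise level, with error $O_P(1)$. They use a comparison with ridge regression that is specific to this prior.
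- **Regression with i.i.d. priors.** Celentano, Fan, Lin and Mei [CFLM] constructed a Bayes-optimal local optimizer and conjectured that it is global. They verified this in regimes where the problem is globally convex.
- **Approximate message passing (AMP).** For $\mathbb Z_2$-synchronization, convergence at fixed $n$ was proved for large $\lambda$ and conjectured for all $\lambda>1$ in [CFM, §6]. For $\lambda$ near $1$, Li and Wei [LW] control $n/\mathrm{polylog}(n)$ iterations.

We prove all three conjectures. The central observation is that the exponential of the TAP *supremum*, viewed as a function of the data, has total mass $O(n^2)$. It therefore cannot be much larger than the true density of the data. This inequality holds under any law of the data. Applying it to perturbed laws identifies the optimizers.

Two techniques have close precedents in spin glass theory. Boursier [Bou] bounds exponential moments of the maximum of the generalized TAP functional of [CPS] in unplanted Ising models, using Slepian's inequality with an auxiliary Gaussian field. Our comparison for tensors is a one-level version of this. The covering in Section 4 adapts an idea of Belius [Be].

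## 2. Models and results

Write $|\cdot|$ for the Euclidean norm of a vector or tensor. On $\mathbb R^n$ put $\langle u,v\rangle=u\cdot v/n$, $\|u\|=|u|/\sqrt n$ and $B=\{u:\|u\|\le1\}$.

The signal $x$ has law $\pi$, an arbitrary probability measure on $B$. Other bounded priors reduce to this case by rescaling.

**(T) Spiked matrices and tensors.** Fix $p\ge2$ and $\lambda>0$. We observe
$$Y=c_nx^{\otimes p}+G,\qquad c_n=\lambda(pn^{p-1})^{-1/2},$$
where $G$ has i.i.d. $N(0,1)$ entries. Let $P_0$ be the law of $G$. Put $H(u)=c_nY\cdot u^{\otimes p}$ and $\xi(r)=\lambda^2r^p/p$. The density of the data with respect to $P_0$ is
$$Z=\int \exp\Big(H(u)-\frac n2\xi(\|u\|^2)\Big)\,\pi(du).$$

**(R) Linear regression.** Fix $\sigma>0$. We observe $X$ and $y=Xx+\sigma\varepsilon$. Here $X\in\mathbb R^{N\times n}$ has i.i.d. $N(0,1/n)$ entries, $\varepsilon\sim N(0,I_N)$, and $N/n\to\alpha\in(0,\infty)$. Let $P_0$ be the law of $X$ times Lebesgue measure in $y$. Put $H(u)=-|y-Xu|^2/(2\sigma^2)$. The density of the data with respect to $P_0$ is
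$$Z=(2\pi\sigma^2)^{-N/2}\int e^{H(u)}\,\pi(du).$$

In both models the signal, noise and design are independent.

**The TAP functional.** Let $\mathcal M$ be the set of probability measures $\mu$ with $D(\mu):=\mathrm{KL}(\mu\,\|\,\pi)<\infty$. For $\mu\in\mathcal M$ write
$$m=\int u\,d\mu,\qquad Q=\|m\|^2,\qquad S=\int\|u\|^2d\mu,\qquad V=S-Q .$$
We choose the sign so that the functional is maximized:
$$F(\mu)=\begin{cases}H(m)-\frac n2\big[\xi(Q)+V\xi'(Q)\big]-D(\mu)&\text{in (T)},\\[3pt] H(m)-\frac N2\log\big(2\pi(\sigma^2+V)\big)-D(\mu)&\text{in (R)}.\end{cases}$$
Let $F^*=\sup_{\mathcal M}F$. No restriction, such as Plefka's condition, is placed on $\mu$.

We will use the Gibbs variational principle,
$$h\cdot m-\frac{n\gamma}2S-D(\mu)\le\log\int e^{h\cdot u-\gamma|u|^2/2}\,\pi(du).\tag{1}$$
Equality holds exactly when $\mu(du)\propto e^{h\cdot u-\gamma|u|^2/2}\pi(du)$.

The supremum $F^*$ is attained, since $D$ is weakly lower semicontinuous and $B$ is compact. The function $F+D$ is smooth in $(m,S)$, and $D$ is convex. Moving along segments shows that a maximizer remains one when $F+D$ is replaced by its linearization there. By (1), every maximizer has the form
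$$\mu(du)\propto e^{h\cdot u-\gamma|u|^2/2}\pi(du),\qquad \gamma=\xi'(Q)\ \text{in (T)},\quad \gamma=\frac{N/n}{\sigma^2+V}\ \text{in (R)}.\tag{2}$$
For a product prior this is a product measure. So $F^*$ is the usual TAP optimum studied in [FMM, CFM, CFLM], up to sign and normalization.

Since $F$ is a continuous function of $(m,S,D)\in\mathbb R^{n+2}$, suprema may be taken over fixed countable families. This settles measurability. Constants $c,C$ depend only on the model parameters. In Theorems 1 and 2 they do not depend on $\pi$. "With high probability" means with probability tending to one.

**Theorem 1 (evidence lower bound).** In both models, for every prior and every $n$,
$$\int e^{F^*}dP_0\le Cn^2 .$$
Consequently, if the data have any probability density $Z'$ with respect to $P_0$, then
$$\mathbb P\big(F^*\ge\log Z'+2\log n+\tau\big)\le Ce^{-\tau}\qquad(\tau\ge0).\tag{3}$$

**Theorem 2 (tightness).** In both models, for every $\delta>0$ there are $c_\delta,C_\delta>0$ such that, for every prior,
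$$\mathbb P(F^*\le\log Z-\delta n)\le C_\delta e^{-c_\delta n}.$$

Together these give $F^*=\log Z+o_P(n)$ at every signal strength, uniformly over all priors on $B$.

Now let $\pi=\nu^{\otimes n}$, where $\nu$ is a fixed law on $[-1,1]$ with second moment $\rho>0$. For independent $x_1\sim\nu$ and $g_1\sim N(0,1)$, put
$$\psi(\gamma)=\mathbb E\log\int e^{(\gamma x_1+\sqrt\gamma g_1)u-\gamma u^2/2}\,\nu(du).$$
The replica-symmetric potential $\Phi$ and the overlap $q(\gamma)$ are
$$\begin{aligned}\text{(T)}\quad&q(\gamma)=(\gamma/\lambda^2)^{1/(p-1)},&\Phi(\gamma)&=\psi(\gamma)-\tfrac{p-1}{2p}\gamma q(\gamma),&&\gamma\ge0;\\ \text{(R)}\quad&q(\gamma)=\rho+\sigma^2-\alpha/\gamma,&\Phi(\gamma)&=\psi(\gamma)-\tfrac{\gamma}2(\rho+\sigma^2)+\tfrac\alpha2\log\tfrac{\gamma}{2\pi\alpha},&&\gamma>0.\end{aligned}$$

Let $\Phi_\star=\max\Phi$. The maximizer is unique for all but countably many $\lambda$, respectively $\sigma$. Indeed, $\Phi$ is affine in $\lambda^{-2/(p-1)}$, respectively $\sigma^2$, with slope strictly monotone in $\gamma$. Two maximizers therefore produce a kink of a convex function. These exceptional values are the first-order phase transitions.

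**Theorem 3 (every near-optimizer is Bayes-optimal).** Suppose $\Phi$ has a unique maximizer $\gamma_\star$, and put $q_\star=q(\gamma_\star)$. Let $\hat\mu$ be any measurable function of the data with $F(\hat\mu)\ge F^*-o_P(n)$, and let $m$ be its mean. Then, in probability, $S(\hat\mu)\to\rho$, $Q(\hat\mu)\to q_\star$, and
$$n^{-p}\big|m^{\otimes p}-\mathbb E[x^{\otimes p}\mid Y]\big|^2\to0\ \text{ in (T)},\qquad \big\|m-\mathbb E[x\mid X,y]\big\|\to0\ \text{ in (R)}.$$
The convergence is uniform over all global maximizers.

The theorem includes the regimes in which AMP is not Bayes-optimal.

**Corollary 4 (the conjecture of [CFLM]).** In (R), assume as in [CFLM] that $\nu$ has at least three support points, that $\gamma_\star$ is unique, and that $\Phi''(\gamma_\star)<0$. Let $\hat\mu=\bigotimes_i\hat\mu_i$ be a measurably chosen global maximizer. Then $F(\hat\mu)=\log Z+o_P(n)$, and for every Lipschitz $f:[-1,1]\to\mathbb R$,
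$$\frac1n\sum_{i=1}^n\mathbb E\Big(\int f\,d\hat\mu_i-\mathbb E[f(x_i)\mid X,y]\Big)^2\to0 .$$

**$\mathbb Z_2$-synchronization** is (T) with $p=2$ and $\nu$ uniform on $\{\pm1\}$. The matrix $\mathsf Y=(Y+Y^\top)/\sqrt{2n}$ is a sufficient statistic. It equals $\frac\lambda nxx^\top+W$ with $W\sim\mathrm{GOE}(n)$. On product measures, $F=-\mathcal F(m)-n\lambda^2/4$, where
$$\mathcal F(m)=J(m)-\frac\lambda2m^\top\mathsf Ym-\frac{n\lambda^2}4(1-\|m\|^2)^2,\qquad J(m)=\sum_i\int_0^{m_i}\operatorname{artanh}s\,ds .$$
Up to a factor $n$ and an additive constant, $\mathcal F$ is the TAP free energy of [CFM].

Put $b(m)=\lambda^2(1-\|m\|^2)$. The AMP iteration is
$$m^k=\tanh h^k,\qquad h^{k+1}=\lambda\mathsf Ym^k-b(m^k)\,m^{k-1}.$$
Spectral initialization takes $h^0$ to be a top eigenvector of $\mathsf Y$ with $\|h^0\|^2=\lambda^2(\lambda^2-1)$, and sets $m^{-1}=\lambda^{-2}h^0$. (The factor is printed as $\lambda$ in [CFM]. The state evolution used there corresponds to $\lambda^{-2}$; see [FVRS, §3].)

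**Theorem 5 (the conjectures of [CFM]).** For every $\lambda>1$, the following hold with high probability.

(a) $\mathcal F$ has exactly two global minimizers. They are the Bayes-optimal local minimizers $\pm m_\star$ of [CFM].

(b) For one choice of sign, spectrally initialized AMP satisfies $\|m^k\mp m_\star\|\le Ce^{-ck}$ simultaneously for all $k\ge0$.

## 3. Proof of Theorem 1

We use Gordon's inequality [Go]. Let $\Xi_{ij}$ and $\Xi'_{ij}$ be centered Gaussian arrays such that
$$\mathbb E\,\Xi_{ij}\Xi_{kl}\ge\mathbb E\,\Xi'_{ij}\Xi'_{kl},\qquad\text{with equality when }i=k.$$
Then, for any constants $a_{ij}$, the variable $\max_i\min_j(\Xi_{ij}+a_{ij})$ is stochastically dominated by $\max_i\min_j(\Xi'_{ij}+a_{ij})$. With a single value of $j$ this is Slepian's inequality. By approximation, $i$ may range over a countable set, and $j$ over a sphere on which the processes are continuous.

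Partition $\mathcal M$ into at most $n^2$ *slices*, indexed by $\sqrt q,w\in\{\frac1n,\frac2n,\dots,1\}$. On a slice $A$,
$$\sqrt q-\tfrac1n\le\sqrt Q\le\sqrt q,\qquad w-\tfrac1n\le V\le w .$$
Put $F_A=\sup_AF$ and $v=\sigma^2+w$, and define
$$\begin{aligned}\text{(T)}\quad&\gamma_A=\xi'(q),&k_A&=\tfrac{p-1}{2p}\gamma_Aq;\\ \text{(R)}\quad&\gamma_A=\tfrac N{nv},&k_A&=\tfrac12\gamma_Aq+\tfrac N{2n}\log(2\pi ev).\end{aligned}$$
Write $\gamma=\gamma_A$. Let $g\sim N(0,I_n)$ be independent of $x$, and put
$$L(g)=\int e^{\sqrt\gamma\,g\cdot u-\gamma|u|^2/2}\pi(du),\qquad g^*=\sqrt\gamma\,x+g .$$
Thus $L$ is the density of the law of $g^*$ with respect to the law of $g$.

**Proposition 6.** For every slice $A$ and every $t\in[0,1]$,
$$\int e^{(1+t)F_A}dP_0\le C\,e^{-tnk_A+Cnt^2}\big(\mathbb E\,L(g^*)^{2t}\big)^{1/2}.$$

Taking $t=0$ and summing over slices gives the integral bound in Theorem 1. Markov's inequality for $e^{F^*}/Z'$ then gives (3).

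*Proof.* Put $\theta=1+t$, and let $z\sim N(0,1)$ be independent of everything else. For $0\le s\le C\sqrt n$, a Gaussian shift gives
$$\mathbb E\,e^{\theta(sz-C|z|/\sqrt n)}=e^{\theta^2s^2/2}\,\mathbb E\,e^{-\theta C|z+\theta s|/\sqrt n}\ge c\,e^{\theta^2s^2/2}.\tag{4}$$
A change of measure and the Cauchy–Schwarz inequality give
$$\mathbb E\big[L(g)^\theta e^{C\|g\|}\big]=\mathbb E\big[L(g^*)^te^{C\|g^*\|}\big]\le C'\big(\mathbb E\,L(g^*)^{2t}\big)^{1/2}.\tag{5}$$

**Model (T).** Under $P_0$, the process $H$ is centered Gaussian with covariance $n\xi(\langle u,u'\rangle)$. Compare
$$\Xi_\mu=H(m)+z\sqrt{n(p-1)\xi(Q)},\qquad \Xi'_\mu=\sqrt{\xi'(Q)}\;g\cdot m .$$
For two measures $\mu,\tilde\mu$, put $\omega=\langle m,\tilde m\rangle$ and $\bar\omega=\|m\|\|\tilde m\|$. The covariance of $\Xi$ minus that of $\Xi'$ is
$$\frac{n\lambda^2}p\big[\omega^p+(p-1)\bar\omega^p-p\,\bar\omega^{p-1}\omega\big].$$
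This is nonincreasing in $\omega\in[-\bar\omega,\bar\omega]$ and vanishes at $\omega=\bar\omega$. So Slepian's inequality applies.

Put $s^2=n(p-1)\xi(q)=2nk_A$. The functions $\sqrt{\xi(Q)}$ and $\sqrt{\xi'(Q)}$ are Lipschitz in $\sqrt Q$. On $A$, the deterministic quantity $a_\mu=F(\mu)-H(m)$ satisfies
$$a_\mu=-\frac n2\xi'(Q)S+\frac n2(p-1)\xi(Q)-D\le-\frac{n\gamma}2S-D+\frac{s^2}2+C .$$
Hence, using (1) in the second line,
$$\begin{aligned}\sup_A(\Xi_\mu+a_\mu)&\ge F_A+sz-C|z|/\sqrt n,\\ \sup_A(\Xi'_\mu+a_\mu)&\le\log L(g)+s^2/2+C+C\|g\|.\end{aligned}$$
Take exponential moments of order $\theta$ and apply (4) and (5):
$$\int e^{\theta F_A}dP_0\le Ce^{(\theta-\theta^2)s^2/2}\big(\mathbb E\,L(g^*)^{2t}\big)^{1/2}.$$
Since $\theta-\theta^2\le-t$, this proves the claim.

**Model (R).** Put
$$r=\sqrt{n\gamma}=\sqrt{N/v},\qquad s=r\sqrt q,\qquad c_0=\frac N2-\frac N2\log(2\pi v).$$
Completing a square gives
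$$H(m)\le\frac{\sigma^2r^2}2-r|y-Xm|=\frac{\sigma^2r^2}2+\min_{|u|=r}u\cdot(Xm-y).$$
On $A$ we have $\sigma^2r^2=N-n\gamma w\le N-n\gamma S+s^2$. Therefore $F\le\tilde F+s^2/2+c_0+C$ on $A$, where
$$\tilde F(\mu)=\min_{|u|=r}u\cdot(Xm-y)-\frac{n\gamma}2S-D .$$

Fix $y$. With an independent $g'\sim N(0,I_N)$, compare
$$\Xi_{\mu,u}=u\cdot Xm+r\sqrt Q\,z,\qquad\Xi'_{\mu,u}=\sqrt Q\,u\cdot g'+\sqrt\gamma\,g\cdot m .$$
The covariance of $\Xi$ minus that of $\Xi'$ is $(r^2-u\cdot\tilde u)(\bar\omega-\omega)$. It is nonnegative and vanishes when $\mu=\tilde\mu$.

Apply Gordon's inequality with $a_{\mu,u}=-u\cdot y-n\gamma S/2-D$, and then (1). We find that
$$\sup_A\tilde F+sz-C|z|/\sqrt n$$
is stochastically dominated by
$$-r|y-\sqrt q\,g'|+\log L(g)+C|g'|/\sqrt n .$$

Now take exponential moments of order $\theta$ and integrate over $y$. By Stirling's formula,
$$\int_{\mathbb R^N}e^{-\theta r|y|}dy=\frac{2\pi^{N/2}\Gamma(N)}{\Gamma(N/2)}(\theta r)^{-N}\le C\Big(\frac{2\pi N}{e}\Big)^{N/2}(\theta r)^{-N}=Ce^{-c_0}\theta^{-N}.$$
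Together with (4), (5) and $\mathbb Ee^{C|g'|/\sqrt n}\le C'$, this yields
$$\int e^{\theta F_A}dP_0\le C\exp\big(-ts^2/2+tc_0-N\log(1+t)\big)\big(\mathbb E\,L(g^*)^{2t}\big)^{1/2}.$$
The exponent is at most $-tnk_A+Nt^2/2$. ∎

## 4. Proof of Theorem 2

Both models can be written as
$$Z=\int e^{H(u)-n\kappa(\|u\|^2)}\pi(du),\qquad F=H(m)-n\kappa(S)+n\Omega(S,Q)-D,$$
where
$$\begin{aligned}\text{(T)}\quad&\kappa(S)=\tfrac12\xi(S),&\Omega(S,Q)&=\tfrac12\big[\xi(S)-\xi(Q)-(S-Q)\xi'(Q)\big];\\ \text{(R)}\quad&\kappa(S)=\tfrac N{2n}\log(2\pi\sigma^2),&\Omega(S,Q)&=-\tfrac N{2n}\log\big(1+(S-Q)/\sigma^2\big).\end{aligned}$$
These functions are $C$-Lipschitz on $0\le Q\le S\le1$.

The standard net bound for the operator norm of a Gaussian matrix or tensor shows that, with probability at least $1-Ce^{-cn}$,
$$\|\nabla H\|\le C\quad\text{and}\quad|\nabla^2H|_{\rm op}\le C\quad\text{on }B.\tag{6}$$

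Fix $\eta\in(0,1)$ and put $\ell=\lceil\eta^{-4}\rceil$. We cover the support of $\pi$ by boundedly many cells, each contributing at most $e^{F^*+C\eta n}$ to $Z$.

### An adaptive tree of cells

For a subspace $U$, let $P_U$ be the orthogonal projection. Using a grid, partition $B$ into *$U$-cells* such that any $u,u'$ in the same cell satisfy
$$\|P_U(u-u')\|\le\eta^2,\qquad\big|\|u\|^2-\|u'\|^2\big|\le\eta .$$
The number of cells is bounded in terms of $\eta$ and $\dim U$. Choosing bases by Gram–Schmidt makes the construction below measurable.

The nodes of the tree are pairs $(E,U)$. At depth $0$, $U=\mathbb Rx$ and $E$ ranges over the $U$-cells. Given a node $(E,U)$, let $m_E$ be the mean of $\pi(\cdot\mid E)$, and put
$$U^+=U+\operatorname{span}\{\nabla H(u):u\in U\}+\mathbb Rm_E .$$
Its children are the pairs $(E\cap E',U^+)$, where $E'$ is a $U^+$-cell. We discard $\pi$-null sets throughout and stop at depth $\ell^2$.

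The map $\nabla H$ is a polynomial of bounded degree. So all dimensions, and the number of possible node positions, are bounded by a constant $C_\eta$.

**Lemma 7.** Every full branch contains a node $(E,U)$ with the following property. There are $\mu\in\mathcal M$ and $v\in B$ such that $D(\mu)\le-\log\pi(E)$, $\nabla H(v)\in U$, and, for all $u\in E$,
$$\|P_Uu-v\|\le2\eta,\qquad\|P_Uu-m(\mu)\|\le5\eta,\qquad\big|\|u\|^2-S(\mu)\big|\le\eta .$$

We call such a node *good*. The good nodes cover $B$ up to a $\pi$-null set.

*Proof.* Let $(E_k,U_k)_{k\le\ell^2}$ be the branch. Choose $u_0\in E_{\ell^2}$ and put $v_k=P_{U_k}u_0$. The increments of $v_k$ are orthogonal and $\|u_0\|\le1$. Hence some $j\le\ell^2-\ell$ satisfies
$$\|v_{j+\ell}-v_j\|\le\ell^{-1/2}\le\eta^2 .$$
Set
$$(E,U)=(E_{j+\ell},U_{j+\ell}),\qquad v=v_j,\qquad\mu=\frac1\ell\sum_{k=j}^{j+\ell-1}\pi(\cdot\mid E_k).$$

Convexity of $D$ gives $D(\mu)\le-\log\pi(E)$. By construction, $\nabla H(v)\in U_{j+1}\subset U$. The bound on $S(\mu)$ holds because $\mu$ is carried by $E_j\supset E$. Also $\|P_Uu-v\|\le2\eta^2$ for $u\in E$.

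It remains to locate $m(\mu)$. For $j\le k<j+\ell$, put $d_k=m_{E_k}-v$, so that $\|d_k\|\le2$. We have
$$\|P_{U_k}d_k\|\le\|P_{U_k}(m_{E_k}-u_0)\|+\|v_k-v_j\|\le2\eta^2 .$$
For $j\le i<k$ we have $d_i\in U_k$, and hence $|\langle d_i,d_k\rangle|\le4\eta^2$. Therefore
$$\|m(\mu)-v\|^2\le4/\ell+4\eta^2\le9\eta^2.$$
The triangle inequality finishes the proof. ∎

### The contribution of a cell

For a node $(E,U)$ and $u\in B$, put $u_1=P_Uu$, $u_2=u-u_1$, and
$$\mathcal R_U(u)=H(u)-H(u_1)-\nabla H(u_1)\cdot u_2 .$$

We use Gaussian conditioning, as in [Bol]. Suppose a standard Gaussian vector is probed by finitely many linear functionals, each chosen measurably from the earlier answers. Given the answers, its projection onto the orthogonal complement of the probes is still standard Gaussian. This follows by induction on the number of probes.

Condition on $x$, and in (R) also on $\varepsilon$. Fix a position in the tree. Along the path to that node, including the node itself, make the following probes for each successive subspace $U$.

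- In (T), probe $G$ with all product tensors having at least $p-1$ factors in $U$.
- In (R), reveal $X$ on $U$, which determines $y$. Then reveal $X^\top$ on $U'=\mathbb Ry+XU$.

These answers determine $\nabla H$ on $U$, and hence the next node. Let $\mathcal G$ be the resulting $\sigma$-field. We claim that, at the final node,
$$\mathbb E\big[e^{\mathcal R_U(u)}\mid\mathcal G\big]\le C_\eta\,e^{n\Omega(\|u\|^2,\|u_1\|^2)}.\tag{7}$$

In (T), let $T$ be the sum of the terms of $(u_1+u_2)^{\otimes p}$ having at least two factors $u_2$. It is orthogonal to $x^{\otimes p}$ and to all probes. So $\mathcal R_U(u)=c_nG\cdot T$ is conditionally centered Gaussian. Its variance is $c_n^2|T|^2=2n\Omega(\|u\|^2,\|u_1\|^2)$, which gives (7).

In (R),
$$\mathcal R_U(u)=-\frac{|Xu_2|^2}{2\sigma^2}\le-\frac{|(I-P_{U'})Xu_2|^2}{2\sigma^2}.$$
The last numerator is conditionally distributed as $\|u_2\|^2\chi^2_{N-\dim U'}$. So the left side of (7) is at most $(1+\|u_2\|^2/\sigma^2)^{-(N-\dim U')/2}$, which again gives (7).

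Apply Markov's inequality and a union bound over positions. With probability at least $1-C_\eta e^{-\eta n}$, every node satisfies
$$\int_E\exp\big(\mathcal R_U(u)-n\Omega(\|u\|^2,\|u_1\|^2)\big)\pi(du)\le e^{\eta n}\pi(E).\tag{8}$$

Assume (6) and (8), and consider a good node with its $\mu$ and $v$. Since $\nabla H(v)\cdot u_2=0$, Lemma 7 gives $|\nabla H(u_1)\cdot u_2|\le C\eta n$ on $E$. Hence
$$H(u)\le H(m(\mu))+\mathcal R_U(u)+C\eta n\qquad(u\in E).$$
Using (8) and the Lipschitz bounds on $\kappa$ and $\Omega$,
$$\int_Ee^{H(u)-n\kappa(\|u\|^2)}\pi(du)\le\pi(E)\,e^{F(\mu)+D(\mu)+C\eta n}\le e^{F^*+C\eta n}.$$
Summing over good nodes gives $Z\le C_\eta e^{F^*+C\eta n}$, with $C$ independent of $\eta$. Choosing $\eta$ small proves Theorem 2. ∎

## 5. Proofs of Theorem 3 and Corollary 4

### Known facts about the evidence

We use the replica-symmetric formula. For i.i.d. priors and all parameter values,
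$$n^{-1}\log Z\to\Phi_\star\quad\text{in }L^1.\tag{9}$$
See [LM] for $p=2$, [LMLKZ, BM] for $p\ge3$, and [BKMMZ] for (R); the last is restated in this form in [CFLM, §2.1]. These results give convergence of the means, and the standard bound $\operatorname{Var}(\log Z)=O(n)$ gives (9). Tensor entries with repeated indices, which some references omit, change $\mathbb E\log Z$ by $O(1)$.

Since $0\le2\psi'\le\rho$, the maximizers of $\Phi$ stay in a compact set under small changes of the parameters. As $\gamma_\star$ is unique, the envelope theorem gives
$$\partial_\lambda\Phi_\star=\frac{\lambda q_\star^p}p\ \text{ in (T)};\qquad\partial_\sigma\Phi_\star=-\sigma\gamma_\star,\quad\partial_\alpha\Phi_\star=-\frac12\log\frac{2\pi e\alpha}{\gamma_\star}\ \text{ in (R)}.\tag{10}$$

We also need the known lower bounds on the Bayes risks:
$$\begin{aligned}\liminf\; n^{-p}\,\mathbb E\big|x^{\otimes p}-\mathbb E[x^{\otimes p}\mid Y]\big|^2&\ge\rho^p-q_\star^p,\\ \liminf\;\mathbb E\big\|x-\mathbb E[x\mid X,y]\big\|^2&\ge\rho-q_\star.\end{aligned}\tag{11}$$
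For completeness, we derive them from (9) and (10).

In (T), the I-MMSE identity shows that $n^{-1}\mathbb E\log Z$ is convex in $\lambda$, with derivative $\frac\lambda pn^{-p}\,\mathbb E|\mathbb E[x^{\otimes p}\mid Y]|^2$. By convexity this derivative converges to $\partial_\lambda\Phi_\star$, which gives the first bound.

In (R), let $\mathsf h_N$ be the differential entropy of an additional response $y_{N+1}$, given the design and $y_1,\dots,y_N$. It is nonincreasing in $N$, and $-\mathbb E\log Z=\sum_{k<N}\mathsf h_k$. Hence $\liminf\mathsf h_N\ge-\partial_\alpha\Phi_\star$. The Gaussian maximum entropy bound gives
$$\mathsf h_N\le\tfrac12\log\Big(2\pi e\big(\sigma^2+\mathbb E\|x-\mathbb E[x\mid X,y]\|^2\big)\Big).$$
The second bound follows.

### A perturbation principle

By Theorems 1 and 2 and (9), $F(\hat\mu)/n\to\Phi_\star$ in probability.

Suppose a statistic $B_n$ satisfies, for each sufficiently small fixed $t$ of either sign,
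$$F(\hat\mu)/n+tB_n\le\Lambda(t)+Ct^2+o_P(1),\tag{12}$$
where $\Lambda(0)=\Phi_\star$ and $\Lambda$ is differentiable at $0$. Dividing by $t$ and letting $t\to0$ from both sides shows that $B_n\to\Lambda'(0)$ in probability.

Each instance of (12) below comes from evaluating a perturbed TAP functional at the same $\hat\mu$, and then applying (3) and (9). From now on $m,S,Q,V$ refer to $\hat\mu$.

**Step 1: $S\to\rho$.** Keep the data fixed, and replace the prior in $F$ by $\pi_t\propto e^{t|u|^2}\pi$. This adds $ntS-n\log\int e^{tu^2}d\nu$ to the functional. Inequality (3) applies to the new functional with $Z'=Z$. It gives (12) with
$$B_n=S,\qquad\Lambda(t)=\Phi_\star+\log\int e^{tu^2}d\nu .$$
Thus $S\to\rho$.

**Step 2: $Q\to q_\star$.** For a product prior, $\log L(g^*)$ is a sum of $n$ i.i.d. terms with mean $\psi(\gamma)$. The $i$th term is bounded in absolute value by $\sqrt\gamma|g_i^*|+\gamma/2$, so the terms are uniformly sub-Gaussian. Proposition 6 gives
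$$\mathbb E\big[e^{(1+t)F_A}/Z\big]\le C\exp\big(nt[\psi(\gamma_A)-k_A]+Cnt^2\big).$$
Fix $t\in(0,1]$. By Markov's inequality, with high probability all slices satisfy
$$(1+t)F_A-\log Z\le nt[\psi(\gamma_A)-k_A]+Cnt^2+3\log n .$$

Let $A$ be the slice containing $\hat\mu$. The left side is then at least $nt\Phi_\star-o_P(n)$. By the definitions,
$$\psi(\gamma_A)-k_A=\begin{cases}\Phi(\gamma_A)&\text{in (T)},\\ \Phi(\gamma_A)+\frac12\gamma_A(\rho-q-w)+o(1)&\text{in (R)}.\end{cases}$$
Step 1 gives $q+w\to\rho$. So in both models $\Phi(\gamma_A)\ge\Phi_\star-Ct-o_P(1)$.

Since $t$ is arbitrary and the maximizer is unique, $\gamma_A\to\gamma_\star$. In (T) this says $Q\to q_\star$. In (R) it says $V\to\alpha/\gamma_\star-\sigma^2$, and so $Q=S-V\to q_\star$.

**Step 3: the overlap in (T).** The tensor $Y+(t/\lambda)c_nx^{\otimes p}$ follows the model with parameter $\lambda+t$. Substituting it for $Y$, with the functional otherwise unchanged, adds $nt\lambda\langle x,m\rangle^p/p$ to $F(\hat\mu)$. Thus (12) holds with
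$$B_n=\lambda\langle x,m\rangle^p/p,\qquad\Lambda(t)=\Phi_\star(\lambda+t).$$
By (10), $\langle x,m\rangle^p\to q_\star^p$.

**Step 4: the overlap in (R).** Put $d=y-Xm$. With high probability, $|d|,|\varepsilon|\le C\sqrt n$.

First perturb the noise level. The data $(X,y+t\varepsilon)$ follow the model with noise level $\sigma+t$. This substitution changes $F(\hat\mu)$ by $-t\,d\cdot\varepsilon/\sigma^2+O(nt^2)$. By (12) and (10),
$$\frac{d\cdot\varepsilon}{n\sigma^2}\to\sigma\gamma_\star.\tag{13}$$

Next rotate the noise into the design. Let $\hat x=x/\|x\|$; if $x=0$, take any fixed vector with $\|\hat x\|=1$. Put $\zeta=X\hat x$. Given $x$, the vectors $\zeta$ and $\varepsilon$ are independent standard Gaussians, independent of the restriction of $X$ to $\hat x^\perp$. Define
$$\zeta_t=\zeta\cos t+\varepsilon\sin t,\qquad\varepsilon_t=\varepsilon\cos t-\zeta\sin t,\qquad X_t=X+(\zeta_t-\zeta)\hat x^\top/n .$$
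Then $(x,X_t,\varepsilon_t)$ has the same law as $(x,X,\varepsilon)$. Put
$$a_t=\cos t+\frac\sigma{\sqrt\rho}\sin t,\qquad b_t=\sigma\cos t-\sqrt\rho\sin t,\qquad y_t=a_tX_tx+b_t\varepsilon_t .$$

The pair $(X_t,y_t/a_t)$ follows the model with noise level $b_t/a_t$. So the log-density of $(X_t,y_t)$, evaluated at that pair, is $n\Lambda(t)+o_P(n)$, where
$$\Lambda(t)=\Phi_\star(b_t/a_t)-\alpha\log a_t .$$
Here $\Phi_\star$ is viewed as a function of the noise level. By (10),
$$\Lambda'(0)=\frac\sigma{\sqrt\rho}\big[\gamma_\star(\rho+\sigma^2)-\alpha\big]=\frac{\sigma\gamma_\star q_\star}{\sqrt\rho}.$$

The coefficients were chosen so that $a_t\sqrt\rho\,\zeta_t+b_t\varepsilon_t=\sqrt\rho\,\zeta+\sigma\varepsilon$. Hence $y_t-y=(\|x\|-\sqrt\rho)(a_t\zeta_t-\zeta)$, which has norm $o_P(\sqrt n)$. It follows that
$$y_t-X_tm=d-t\langle\hat x,m\rangle\varepsilon+O(t^2\sqrt n)+o_P(\sqrt n),$$
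with the errors measured in Euclidean norm. Thus (12) holds with $B_n=\langle\hat x,m\rangle\,d\cdot\varepsilon/(n\sigma^2)$.

By (13), $\langle\hat x,m\rangle\to q_\star/\sqrt\rho$. Therefore $\langle x,m\rangle\to q_\star$.

**Step 5: conclusion.** By bounded convergence,
$$n^{-p}\,\mathbb E|x^{\otimes p}-m^{\otimes p}|^2\to\rho^p-q_\star^p\ \text{ in (T)},\qquad\mathbb E\|x-m\|^2\to\rho-q_\star\ \text{ in (R)}.$$
Since $m$ is a function of the data, each risk equals the Bayes risk plus the mean squared distance to the posterior mean. By (11), that distance tends to zero.

For uniformity, suppose some global maximizer violates one of the conclusions by more than $\delta$. Then so does a member of a fixed countable dense family with $F>F^*-1$. Select the first such member when one exists, and otherwise the first member with $F>F^*-1$. Applying the result to this selection shows that the event has vanishing probability. ∎

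### Proof of Corollary 4

The statement about the value follows from Theorems 1 and 2. For the marginals we use two results of [CFLM, §3.1], valid under the stated assumptions.

1. With high probability there is a local optimizer $\mu'$ with $F(\mu')/n\to\Phi_\star$ whose marginal moments are *consistent*. This means that its vectors of marginal first and second moments are within $o_P(1)$ of those of the posterior in the norm $\|\cdot\|$.
2. Every local optimizer with consistent marginal moments satisfies the conclusion of the corollary for all Lipschitz $f$.

So it suffices to show that $\hat\mu$ has consistent marginal moments.

Put $\nu_{h,\gamma}\propto e^{hu-\gamma u^2/2}\nu$. By stationarity, each of $\hat\mu$ and $\mu'$ has the form $\bigotimes_i\nu_{h_i,\gamma}$, with its own $\gamma$ given by (2); see [CFLM, §2.2] for $\mu'$. Theorem 3 applies to both measures. Hence their mean vectors are consistent, and both values of $\gamma$ tend to $\gamma_\star$.

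The map $(h,\gamma)\mapsto\nu_{h,\gamma}$ extends continuously to $h=\pm\infty$, and its mean is strictly increasing in $h$. By compactness, for $\gamma$ near $\gamma_\star$, its second moment is a uniformly continuous function of its mean and $\gamma$. The second-moment vectors of $\hat\mu$ and $\mu'$ are therefore within $o_P(1)$ of each other. ∎

## 6. Proof of Theorem 5

Here $2\psi'(\gamma)=\mathbb E\tanh^2(\gamma+\sqrt\gamma g_1)$. This function is strictly concave, vanishes at $0$, and has slope $1$ there [CFM, Appendix A.2]. So for every $\lambda>1$ the potential has a unique maximizer, and $q_\star>0$.

We use the following results of [CFM]. All hold for every $\lambda>1$.

**(F1)** [Theorem 2.1(a).] For some $\iota>0$, with high probability, $\mathcal F$ has exactly one pair of critical points $\pm m_\star$ satisfying $n^{-2}|mm^\top-\mathbb E[xx^\top\mid\mathsf Y]|^2<\iota$.

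**(F2)** [§§4.4–4.5 and Appendix B.4.] For some $r_0,\tau>0$, with high probability, both matrices
$$K^\pm(u)=\nabla^2J(u)+b(u)I\mp\Big(\lambda\mathsf Y+\frac{2\lambda^2}nuu^\top\Big)$$
are $\succeq2\tau I$ for all $u\in(-1,1)^n$ with $\|u-m_\star\|\le r_0$.

**(F3)** [Appendix A.2.] $\lambda^2(1-q_\star)<1$.

**(F4)** [Appendix B.3, using the state evolution of [MV].] For every $\delta>0$ there is $k_0\ge2$ such that, with high probability, $m^{k_0}$ and $m^{k_0-1}$ are within $\delta$ of the same one of $\pm m_\star$ in the norm $\|\cdot\|$.

**Part (a).** By (2), the global minimizers of $\mathcal F$ lie in $(-1,1)^n$, so they are critical points. By Theorem 3, with high probability they all satisfy the inequality in (F1). Since $\mathcal F$ is even, they are exactly $\pm m_\star$. Theorem 3 also gives $\|m_\star\|^2\to q_\star>0$, so the two points are distinct.

**Part (b).** We construct a Lyapunov function of two consecutive iterates. Such functions are classical for parallel dynamics of symmetric networks [MW]. The following one accounts exactly for the varying Onsager coefficient:
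$$\mathcal L(u,v)=J(u)+J(v)-\lambda u^\top\mathsf Yv-\frac{n\lambda^2}2(1-\|u\|^2)(1-\|v\|^2).$$
It is symmetric, and $\nabla_u\mathcal L=\operatorname{artanh}u-\lambda\mathsf Yv+b(v)u$. Hence $z_\star=(m_\star,m_\star)$ is a critical point. Write
$$z_k=(m^k,m^{k-1}),\qquad b_k=b(m^k),\qquad\Delta_k=m^{k+1}-m^{k-1},\qquad\mathcal E_k=\mathcal L(z_k)-\mathcal L(z_\star).$$

*Descent.* By the AMP recursion,
$$\mathcal L(u,m^k)-\frac{b_k}2|u-m^{k-1}|^2=J(u)-u\cdot h^{k+1}+\text{const}.$$
The right side is $1$-strongly convex in $u$ and is minimized at $m^{k+1}$. Comparing $u=m^{k-1}$ with $u=m^{k+1}$ gives, for $k\ge1$,
$$\mathcal E_k-\mathcal E_{k+1}\ge\frac{1-b_k}2|\Delta_k|^2.\tag{14}$$

*Local convexity.* Work on the high-probability event where (F2) holds and $|\mathsf Y|_{\rm op}\le\lambda+3$. For small $r\le r_0$, let
$$\mathcal O=\{z\in(-1,1)^{2n}:|z-z_\star|\le r\sqrt n\}.$$
The Hessian of $\mathcal L$ has diagonal blocks $\nabla^2J(u)+b(v)I$ and $\nabla^2J(v)+b(u)I$. Its upper off-diagonal block is $-\lambda\mathsf Y-2\lambda^2uv^\top/n$.

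Given $(u,v)\in\mathcal O$, let $w_i$ be whichever of $u_i,v_i$ has smaller absolute value. Then $\|w-m_\star\|\le r$, and both $\nabla^2J(u)$ and $\nabla^2J(v)$ dominate $\nabla^2J(w)$. Replacing $u,v$ by $w$ in the remaining terms costs at most $Cr$ in operator norm. Thus
$$\nabla^2\mathcal L(u,v)\succeq\nabla^2\mathcal L(w,w)-CrI .$$

In sum and difference coordinates, $\nabla^2\mathcal L(w,w)$ is block diagonal with blocks $K^\pm(w)$. So for small $r$, (F2) gives $\nabla^2\mathcal L\succeq\tau I$ on the convex set $\mathcal O$. Consequently,
$$\frac\tau2|z-z_\star|^2\le\mathcal L(z)-\mathcal L(z_\star)\le\frac1{2\tau}|\nabla\mathcal L(z)|^2\qquad(z\in\mathcal O).\tag{15}$$
By (F3) and part (a), we may also assume that $b(u)\le1-c$ for $(u,v)\in\mathcal O$.

*The iterates stay in $\mathcal O$.* The map $z_k\mapsto z_{k+1}$ fixes $z_\star$ and is $C_1$-Lipschitz on the cube, for some $C_1\ge1$. Suppose that
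$$z_k\in\mathcal O\quad\text{and}\quad\mathcal E_k\le\frac{\tau r^2n}{2C_1^2}.\tag{16}$$
Then (15) gives $|z_k-z_\star|\le r\sqrt n/C_1$, so $z_{k+1}\in\mathcal O$. By (14), $\mathcal E_{k+1}\le\mathcal E_k$. Hence (16) persists for all later $k$.

Choose the sign of $m_\star$ according to (F4). The summands of $J$ are $\frac12$-Hölder on $[-1,1]$, so (F4) gives $\mathcal E_{k_0}\le C\sqrt\delta\,n$. For small $\delta$, (16) therefore holds at $k_0$.

*The rate.* The recursion gives
$$\nabla\mathcal L(z_{k+1})=\big(b_k\Delta_k,\ h^k-h^{k+2}\big).$$
The map $(u,v)\mapsto\lambda\mathsf Yu-b(u)v$ is $C$-Lipschitz on the cube. Hence $|h^{k+2}-h^k|\le C(|\Delta_k|+|\Delta_{k-1}|)$.

For $k>k_0$, (15) and (14) now give
$$\mathcal E_{k+1}\le C\big(|\Delta_k|^2+|\Delta_{k-1}|^2\big)\le C_2(\mathcal E_{k-1}-\mathcal E_{k+1}).$$
So $\mathcal E_{k+1}\le\frac{C_2}{1+C_2}\mathcal E_{k-1}$. By (15), $\|m^k-m_\star\|\le Ce^{-ck}$ for $k\ge k_0$. Increasing $C$ covers the first $k_0$ iterates. ∎

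## 7. Scope

All results assume Gaussian noise and, in regression, Gaussian design. Theorems 1–3 concern the optimization problem and make no claim that it can be solved efficiently. The error in Theorem 2 is only $o(n)$; for spherical regression, [LY] is sharper. Finally, [CFM] proposed to derive Theorem 5(a) from a low-dimensional numerical inequality. Our proof neither uses nor establishes that inequality.
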